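\documentclass[11pt]{amsart}
\usepackage{amssymb, amsfonts, amsmath}
\usepackage{hyperref}
\usepackage{enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{afirm}[theorem]{Affirmation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Extension theorem]{Extension theorem for Lipschitz isotopies in codimension at least three}
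\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for definable families of codimension at least three in $\R^n$, $n\ge5$, definable outer Lipschitz triviality implies ambient Lipschitz triviality. The singularities are arbitrary and the bound on the codimension is sharp. It follows that conical germs of codimension at least three have no microknots.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Two subsets of $\R^n$ are \emph{outer} bi-Lipschitz equivalent if some bijection between them is bi-Lipschitz for the Euclidean distance. They are \emph{ambient} bi-Lipschitz equivalent if the bijection can be chosen to extend to a bi-Lipschitz homeomorphism of $\R^n$. This paper asks when the first relation implies the second, for sets and germs of any dimension that are semialgebraic or, more generally, definable in an o-minimal structure.

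Birbrair and Gabrielov \cite{BG} found that the implication can fail for germs with the same embedded topology. With Brandenbursky \cite{BBG}, they showed that for surfaces in $\R^4$ the failure is as rich as knot theory. Their examples are not Lipschitz normally embedded (LNE), which means that the inner and outer metrics are not comparable. This suggested the following.

\begin{conjecture}[\cite{BG}]\label{conj}
For LNE semialgebraic surface germs, outer bi-Lipschitz equivalence and ambient topological equivalence together imply ambient bi-Lipschitz equivalence.
\end{conjecture}

Birbrair, Denkowski, Medeiros and Sampaio disproved it by means of \emph{microknots}: knots of size $t^\beta$, $\beta>1$, tied in the link of radius $t$.

\begin{theorem}[\cite{BDMS}]\label{thm:BDMS}
Every non-trivial knot is the link of two LNE surface germs in $\R^4$ which are both outer bi-Lipschitz equivalent to the cone over a circle, but are not ambient bi-Lipschitz equivalent to each other.
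\end{theorem}

Birbrair, Mendes and Nu\~no-Ballesteros \cite{BMN} have since found microknots in surfaces parametrized by polynomials. In their terminology, a germ contains a microknot if it is outer, but not ambient, bi-Lipschitz equivalent to its tangent cone.

On the positive side, LNE surfaces in $\R^3$ are treated in \cite{BM}. The general result is due to Birbrair, Fernandes and Jelonek \cite{BFJ}: semialgebraic outer equivalences between closed $k$-dimensional sets extend to $\R^n$ if $n\ge 2k+2$, or if $n\ge 2k+1$ in the case of germs. For surface germs, the general position condition $n\ge2k+1$ coincides with the codimension condition $n\ge k+3$. In higher dimensions the two are far apart. Linked spheres show that an individual map need not extend in the range between them, so the natural question there concerns deformations. In piecewise linear topology it was answered by Hudson, Zeeman and Lickorish \cite{HZ,Lic,Hud}: isotopies of polyhedra of codimension at least three are ambient.

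Our main result is the Lipschitz counterpart of this theorem. Lipschitz isotopies are introduced in Definition \ref{def:lip}. They include all definable isotopies by uniformly bi-Lipschitz embeddings.

\begin{customthm}{\ref*{main}}
Let $n\ge5$ and let $X\subset\R^n$ be a compact definable set with $\dim X\le n-3$. Every $L$-Lipschitz isotopy of $X$ extends to an $L'$-Lipschitz isotopy of $\R^n$, where $L'$ depends only on $X$ and $L$.
\end{customthm}

The set $X$ need not be LNE, its singularities need not be isolated, and nothing is assumed about the embedded topology. Thus definable outer Lipschitz triviality of a family of germs implies its ambient Lipschitz triviality in real codimension at least three, and so in complex codimension at least two (Corollary \ref{cor:families}). In codimension two the theorem fails in every $\R^n$, $n\ge4$ (Remark \ref{rem:sharp}). The extension is smooth outside $X$, but we do not claim that it is definable.

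The theorem also applies to individual germs. Call a germ \emph{conical} if it is definably outer bi-Lipschitz equivalent to a cone, and \emph{smoothly conical} if the base of this cone can be taken to be a closed $C^1$ manifold. The next result excludes microknots in the sense of \cite{BMN}.

\begin{customthm}{\ref*{thm:cone}}
For $n\ge5$, every conical germ of codimension at least three in $\R^n$ is ambient bi-Lipschitz equivalent to its tangent cone.
\end{customthm}

The germs of Theorem \ref{thm:BDMS} are smoothly conical. For this class, the higher-dimensional form of Conjecture \ref{conj} becomes true in codimension at least three. We have to leave out links of dimension four.

\begin{customthm}{\ref*{thm:BG}}
Let $X,Y\subset\R^n$ be smoothly conical germs of dimension $k\le n-3$, where $n\ge6$ and $k\ne5$. If their embedded links are homeomorphic, then $X$ and $Y$ are ambient bi-Lipschitz equivalent.
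\end{customthm}

Earlier extension theorems for isotopies in the Lipschitz category start from more data. Those based on Sullivan's theory \cite{TV,Luu88,Ala} work with maps already defined on an open set, or with locally flat ones. Mostowski's method \cite{Mos} integrates Lipschitz vector fields, whereas even the family $x\mapsto(x,|x-s|)$ has a discontinuous velocity.

If one corrects an extension one scale after another, the Lipschitz constants multiply. To avoid this, we construct at each scale, independently of the other scales, a smooth isotopy of a neighborhood of $X$, called a \emph{carrier}. We then show that consecutive carriers differ by a controlled ambient isotopy, so that the product of all the corrections telescopes. The basic tool is a covering statement with bounded displacement (Proposition \ref{prop:smoothcover}). Statements of this kind in the piecewise linear setting appear in the work of Miller \cite{Mil}, Edwards \cite{Edw} and Melikhov \cite{Mel}; we prove the relative and uniform versions that we need. Obtaining uniform constants from compactness and a finite coloring is a method familiar from the work of Tukia and V\"ais\"al\"a \cite{TV}.

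\section{Preliminaries}

We fix an o-minimal structure on the real field, which need not be polynomially bounded; see \cite{vdD} for the standard facts. Maps are assumed definable only when this is stated. We write $I=[0,1]$, and $N_r(A)$ is the open $r$-neighborhood of $A$. Unless stated otherwise, $n\ge5$.

\begin{definition}
An \emph{isotopy} of a subset $A$ of $\R^n$ or $\Sp^n$ is a continuous family $\Theta=(\Theta_s)_{s\in I}$ of embeddings of $A$ in that space, with $\Theta_0$ the inclusion. It is \emph{ambient} if the $\Theta_s$ are homeomorphisms of the whole space. Products and inverses are taken for each $s$ separately.

The \emph{displacement} of $\Theta$ is $\sup_{y,s}|\Theta_s(y)-y|$. A point $y$ is \emph{stationary} if $\Theta_s(y)=y$ for all $s$, and $\Theta$ is \emph{supported in} $S$ if all points outside $S$ are stationary. The \emph{trace} of $E\subset A$ is $\tr_\Theta(E)=\bigcup_s\Theta_s(E)$.
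\end{definition}

\begin{remark}\label{rem:trace}
Since each $\Theta_s$ is injective, a stationary point of $A\setminus E$ never lies in $\tr_\Theta(E)$. An ambient isotopy supported in $S$ maps $S$ onto itself.
\end{remark}

\begin{definition}\label{def:lip}
An isotopy $f$ of $A\subset\R^n$ is an \emph{$L$-Lipschitz isotopy} if every $f_s$ is $L$-bi-Lipschitz and, for all $x,y\in A$, the path $s\mapsto f_s(x)-f_s(y)$ has length at most $L|x-y|$.
\end{definition}

\begin{remark}\label{rem:definable}
A definable isotopy by $L$-bi-Lipschitz embeddings is a Lipschitz isotopy. Indeed, each coordinate of $f_s(x)-f_s(y)$ is bounded by $L|x-y|$, and by cell decomposition it is piecewise monotone in $s$, with a number of pieces bounded independently of $x,y$.
\end{remark}

\begin{theorem}[\cite{LS,vdD2}]\label{thm:limits}
A Hausdorff limit of compact sets of dimension at most $k$, taken from one definable family, is definable and has dimension at most $k$.
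\end{theorem}

\begin{definition}
An embedding with compact image $T\subset\Sp^n$ is \emph{$1$-LCC} if every neighborhood $W$ of a point of $T$ contains a neighborhood $W'$ of that point such that loops in $W'\setminus T$ are contractible in $W\setminus T$.
\end{definition}

\begin{remark}\label{rem:LCC}
Let $T$ be compact and definable, with $\dim T\le n-3$. Every Lipschitz embedding $g:T\to\R^n$ is $1$-LCC. Indeed, if $u$ is a smooth map of a $2$-disc, the differences $g(x)-u(w)$ form a set of measure zero, so almost every translate of $u$ misses $g(T)$. In particular, every embedding with a compact definable image of codimension at least three is $1$-LCC.
\end{remark}

We use the following classical results. Homeomorphism groups carry the uniform topology.

\begin{theorem}\label{thm:top}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Local unknotting; \cite{BS,Edw}, \cite[\S7.3]{DV}.)} Let $T$ be a compact polyhedron with $\dim T\le n-3$, and let $e:T\to\Sp^n$ be a $1$-LCC embedding. For every $\eps>0$, each $1$-LCC embedding sufficiently close to $e$ has the form $\psi e$, with $\psi$ a homeomorphism of $\Sp^n$ that is $\eps$-close to the identity.
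\item \textup{(\cite[Theorem 0]{Sie}.)} The homeomorphism group of a compact polyhedron is locally contractible.
\item \textup{(A special case of \cite[Theorem 1.2]{Mic}.)} Let $\mathcal K$ be a closed, locally path-connected subgroup of a completely metrizable group. A lower semicontinuous family of left cosets of $\mathcal K$, parametrized by $I$, has a continuous selection near each point of $I$.
\item \textup{(\cite[Corollary 1.2]{EK}.)} An isotopy of a neighborhood of a compact set $K\subset\Sp^n$ agrees on $K$ with an ambient isotopy.
\item \textup{(Sliced concordance implies isotopy; \cite[Essay II, \S2]{KS}.)} Let $M$ be a smooth $n$-manifold without boundary and let $C\subset M$ be closed. Let $\Sigma$ be a smooth structure on $M\times I$ for which the projection to $I$ is a submersion. Suppose that $\Sigma$ induces the given structure on $M\times\{0\}$ and is the product structure near $C\times I$. Then there is an isotopy $h$ of $M$ by homeomorphisms, stationary near $C$, such that $(y,s)\mapsto(h_s(y),s)$ is a diffeomorphism from $M\times I$ to $(M\times I)_\Sigma$.
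\end{enumerate}
\end{theorem}

The next proof combines local contractibility with selection, in the manner of Dyer and Hamstrom \cite{DH}.

\begin{proposition}\label{prop:top}
Let $T\subset\Sp^n$ be compact and definable, with $\dim T\le n-3$, and let $g$ be an isotopy of $T$ by $1$-LCC embeddings. For every $\eps>0$ there is an ambient isotopy $H$ such that, for all $s$, $H_s(T)=g_s(T)$ and $H_s|_T$ is $\eps$-close to $g_s$.
\end{proposition}

\begin{proof}
Triangulate the pair $(\Sp^n,T)$ so finely that $\diam g_s(\sigma)<\eps$ for all $s$ and all closed simplices $\sigma$ of $T$. Let $\mathcal K$ be the group of homeomorphisms of $\Sp^n$ that preserve each such $\sigma$.

This group is locally path-connected. To see this, form a polyhedron $Q$ by attaching to $\Sp^n$ a separate copy of $\sigma\times I$ along each $\sigma=\sigma\times\{0\}$. An element of $\mathcal K$ close to the identity extends to $Q$ as a product. By Theorem \ref{thm:top}(b), the extension is joined to the identity by a path of homeomorphisms of $Q$ close to the identity. These preserve $\Sp^n$, which is the set where $Q$ has local dimension $n$. They therefore preserve each component $\sigma\times(0,1]$ of $Q\setminus\Sp^n$, and hence each $\sigma$.

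Let $F(s)$ be the set of homeomorphisms $\psi$ of $\Sp^n$ with $\psi(\sigma)=g_s(\sigma)$ for all $\sigma$. By Theorem \ref{thm:top}(a), the condition $F(s)\neq\emptyset$ is open and closed in $s$, and $F$ is lower semicontinuous. Since $F(0)=\mathcal K$, every $F(s)$ is a coset of $\mathcal K$. The local selections given by Theorem \ref{thm:top}(c) can be joined, after right multiplication by elements of $\mathcal K$, into a selection $H$ with $H_0=\id$.
\end{proof}

\begin{proposition}\label{prop:smoothing}
Every ambient isotopy $H$ of $\Sp^n$ is a uniform limit of isotopies by diffeomorphisms that are $C^\infty$ in $(y,s)$.
\end{proposition}

\begin{proof}
Say that $H$ is smooth near a compact set $C$ if $(y,s)\mapsto(H_s(y),s)$ is a local diffeomorphism near $C\times I$. Suppose that this holds, and let $K$ be a compact subset of an open set $M$. Pull back the smooth structure of $\Sp^n\times I$ to $M\times I$. Theorem \ref{thm:top}(e), applied to a small closed neighborhood of $C$, gives an isotopy $h$ of $M$ such that $Hh$ is smooth on $M$. By Theorem \ref{thm:top}(d), there is an ambient isotopy $h'$ supported in $M$, equal to $h$ near $K$ and stationary near $C$. Then $Hh'$ is smooth near $C\cup K$.

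For any $\eta>0$, the sphere is covered by $n+1$ compact sets, each having a neighborhood whose components have diameter less than $\eta$. Treating them in turn, we make $H$ smooth by composing it on the right with an isotopy of displacement at most $(n+1)\eta$.
\end{proof}

\section{Thin Sets and Carriers}

\begin{definition}\label{def:thin}
A \emph{grid of mesh $h$} is a translate of the cubical decomposition of $\R^n$ with vertex set $h\mathbb Z^n$. A \emph{thin domain} is a bounded open set $V$ whose complement is a subcomplex of a grid and contains its whole $2$-skeleton. Its \emph{depth function} is
$$d(y)=h^{-1}\dist_\infty(y,\R^n\setminus V)\in[0,1/2],$$
where the distance is taken in the maximum norm. A \emph{thin set} $V$ is a finite disjoint union of thin domains, called its \emph{pieces}; each piece has its own grid and depth function. We put $V(\rho)=\{d>\rho\}$ and call $P=\{d=1/2\}$ the \emph{core} of $V$.
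\end{definition}

\begin{remark}\label{rem:core}
Use coordinates in which the grid of a piece is the integer grid. A point of the core has at least three half-integer coordinates. Hence $P$ lies in finitely many $(n-3)$-planes parallel to coordinate planes.

The flow of $\dot y_i=\sin 2\pi y_i$ preserves each cube and does not decrease $d$. For $\rho'>0$, it makes $d$ tend to $1/2$ uniformly on $\{d\ge\rho'\}$. Cutting off this vector field, we obtain the following. If $0<\rho<\rho'$, there is a diffeomorphism with compact support in $V(\rho)$ which preserves each cube of each piece and maps $V(\rho')$ into any prescribed neighborhood of $P$.
\end{remark}

When an isotopy is extended by cutting off its velocity, a point may be picked up and released many times, and so travel far. On a thin set this can be prevented.

\begin{proposition}\label{prop:smoothcover}
Let $V$ be a thin set with meshes at most $h$, and let $0<\rho<\rho'<1/4$. Let $\Theta$ be an isotopy of $O=V(\rho)$ by smooth embeddings, $C^\infty$ in $(y,s)$, supported in $S\subset O$ and of displacement at most $D$, where $D\ge h$. Then there is an ambient isotopy $G$ by diffeomorphisms, $C^\infty$ on each of finitely many closed time intervals, such that:
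\begin{enumerate}
\item $G=\Theta$ on $V(\rho')$;
\item $G$ has displacement at most $8nD$;
\item $G$ is supported in $\tr_\Theta(O\cap N_{8nh}(S))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $h=1$. We first perturb $\Theta$. Put $K=\{d\ge1/4\}$ and $e=(1,\dots,1)$. Choose a smooth function $\varphi$ with values in $[0,1]$ and compact support in $O\cap N_4(S)$, equal to $1$ on $K\cap N_3(S)$. Set
$$Y_s(p)=p+\varphi(p)\big(z(s)e+\zeta(s)\big),\qquad \tilde\Theta_s=\Theta_sY_s .$$
Here $z$ is a piecewise linear zigzag with $z(0)=0$, $|z'|=\Lambda$ and $|z|\le\sigma$, and $\zeta:I\to\R^n$ is a polynomial of degree at most $2n$ with $\zeta(0)=0$ and $|\zeta'|<\sigma$. We choose $\Lambda$ large and then $\sigma$ small. The $Y_s$ are then diffeomorphisms $C^1$-close to the identity, and $\tilde\Theta$ has displacement at most $2D$.

Let $w_s=(D\Theta_s)^{-1}\partial_s\Theta_s$. The corresponding field for $\tilde\Theta$ is
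$$\tilde w_s(p)=DY_s(p)^{-1}\Big(w_s(Y_s(p))+\varphi(p)\big(z'(s)e+\zeta'(s)\big)\Big).$$
At a point $p\in K$, either $\varphi(p)=1$ or $w_s(Y_s(p))=0$. Our choice of $\Lambda$ and $\sigma$ therefore gives
\begin{equation}\label{eq:cone}
\tilde w_s(p)\in \operatorname{sign}(z'(s))\,\Gamma\qquad(p\in K),
\end{equation}
where $\Gamma=\{t(e+u): t\ge0,\ \|u\|_\infty\le1/2\}$. This is a closed convex cone, and all coordinates of its nonzero vectors are positive.

A \emph{chain} consists of points $p_1,\dots,p_{n-1}\in P\cap N_3(S)$ and times $0<t_1<s_2<t_2<\dots<t_{n-2}<s_{n-1}\le1$ such that
$$\tilde\Theta_{t_i}(p_i)=\tilde\Theta_{s_{i+1}}(p_{i+1}),\qquad i=1,\dots,n-2 .$$
These are $n(n-2)$ equations. Since $\varphi(p_i)=1$ and the values of $\zeta$ at the $2(n-2)$ times vary independently, the equations are submersive in $\zeta$. The points and times range over finitely many manifolds, on which the equations are smooth, of dimension at most
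$$(n-1)(n-3)+2(n-2)=n(n-2)-1 .$$
So for almost every $\zeta$ there is no chain. Fix such a $\zeta$.

For large $\nu$, let $\chi_\nu$ be a smooth function with values in $[0,1]$, equal to $1$ near $P$ and with compact support in $N_{1/\nu}(P)$. Let $G^\nu$ be the flow of the vector field $(\chi_\nu\,\partial_s\tilde\Theta_s)\circ\tilde\Theta_s^{-1}$, extended by zero. It agrees with $\tilde\Theta$ near $P$ and is supported in $\tr_\Theta(O\cap N_4(S))$.

\begin{afirm}
For large $\nu$, every trajectory of $G^\nu$ has diameter at most $4nD$.
\end{afirm}

\begin{proof}
For a trajectory $y(s)$ put $p(s)=\tilde\Theta_s^{-1}(y(s))$, whenever this is defined. Call $s$ \emph{active} if $p(s)\in\operatorname{supp}\chi_\nu$. The trajectory moves only at active times.

Suppose first that $p(s_0)\notin N_2(S)$ at some active time $s_0$. Let $h_0$ be the least mesh and put $\sigma'=(\sqrt n+1)\sigma+1/\nu$. The point $y_0=y(s_0)$ is within $\sigma'$ of $P$, and the ball $B=B(y_0,h_0/8)$ lies in $O\setminus S$. On $B$ the vector field is $z'e+\zeta'$ multiplied by a function with values in $[0,1]$, and it vanishes at distance more than $\sigma'$ from $P$. So, as long as the trajectory stays in $B$, we have $y(s)=y_0+t(s)e+u(s)$, where $t(s_0)=0$, $|u|\le\sigma$, and $t'=0$ whenever $t$ is outside
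$$J=\{t:\dist(y_0+te,P)\le\sigma+\sigma'\}.$$
Thus $|t(s)|$ is at most the measure of $J$. If $P$ lies in $q$ hyperplanes of the form $\{y_i=\mathrm{const}\}$, this measure is at most $2q(\sigma+\sigma')$. The numbers $q$ and $h_0$ were fixed before $\sigma$. For small $\sigma$ and large $\nu$, the trajectory therefore never leaves $B$.

For the remaining trajectories, $p(s)\in N_2(S)$ at all active times. Suppose that for infinitely many $\nu$ one of them, $y_\nu$, has diameter greater than $4nD$. The speeds are bounded independently of $\nu$, so a subsequence converges uniformly to a path $y$ of diameter at least $4nD$. This path is locally constant outside the closed set
$$E=\{s: y(s)\in\tilde\Theta_s(P\cap\overline{N_2(S)})\}.$$
Let $s_0\in E$. Near $s_0$ the paths $p_\nu$ lie in $K$, converge to $p(s)=\tilde\Theta_s^{-1}(y(s))$, and satisfy
$$p_\nu'=-(1-\chi_\nu(p_\nu))\,\tilde w_s(p_\nu).$$
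By \eqref{eq:cone}, on a short interval on either side of $s_0$, the increments of $p$ all lie in $\Gamma$ or all lie in $-\Gamma$. On the other hand, every point of $P$ close to $p(s_0)$ shares a coordinate with $p(s_0)$. So if $s\in E$ is close to $s_0$, then $p(s)=p(s_0)$, and by monotonicity $p$ is constant between $s$ and $s_0$.

It follows that $E$ has finitely many components and that $p$ is constant on each of them. Between consecutive components of positive length, $y$ is constant. Hence $n-1$ components of positive length would produce a chain, so there are at most $n-2$. On each of them $y$ has diameter at most $4D$. This gives $\diam y(I)\le4(n-2)D$, a contradiction.
\end{proof}

Fix such a $\nu$. By Remark \ref{rem:core}, choose a diffeomorphism $\kappa$ with compact support in $O$, moving points by at most $\sqrt n$, which maps $V(\rho')$ into the set where $G^\nu=\tilde\Theta$. For a diffeomorphism $\beta$ with compact support in $O$, write $\beta^{(s)}$ for $\Theta_s\beta\Theta_s^{-1}$, extended by the identity. Put
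$$G_s=(\kappa^{(s)})^{-1}\,(Y_s^{(s)})^{-1}\,G^\nu_s\,\kappa .$$
Then $G_0=\id$ and (1) holds. The displacement is at most $2(2D+\sqrt n)+4nD+\sqrt n\le8nD$.

For (3), let $y\notin\tr_\Theta(O\cap N_{8n}(S))$. If $y\notin O$, then $y\notin\tr_\Theta(O)$, and all four factors fix $y$. If $y\in O$, then $y$ and $\kappa(y)$ are stationary points outside $N_4(S)$. By Remark \ref{rem:trace}, the two middle factors fix $\kappa(y)$. Since $\kappa^{(s)}(y)=\kappa(y)$, we get $G_s(y)=y$.
\end{proof}

We now add bounds on the derivatives.

\begin{definition}\label{def:regular}
An isotopy $\Theta$ of an open set $O\subset\R^n$ by $C^\infty$ maps is \emph{$\lambda$-regular} if:
\begin{enumerate}[label=(R\arabic*)]
\item each $\Theta_s$ is $\lambda$-bi-Lipschitz, and each $D\Theta_s$ is $\lambda$-Lipschitz on $O$;
\item for every unit ball $B$, the path $s\mapsto\Theta_s|_{O\cap B}$ is continuous and has length at most $\lambda$ in the $C^1$ norm.
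\end{enumerate}
\end{definition}

\begin{remark}\label{rem:regular}
Regularity is unaffected by reparametrizing $I$, and it bounds the displacement by $\lambda$. By the chain rule, products of regular isotopies and inverses of regular ambient isotopies are regular. So is the union of $\lambda$-regular ambient isotopies supported in sets at mutual distance at least $1$. In each case the new constant depends only on $n$ and the old constants.
\end{remark}

\begin{proposition}\label{prop:cover}
For every $\lambda$ there is $\lambda'$ with the following property. Let $V$ be a thin set of diameter at most $\lambda$, with meshes in $[1/\lambda,h]$, and let $\rho\in[1/\lambda,1/8]$. Let $\Theta$ be a $\lambda$-regular isotopy of $V(\rho)$, supported in $S\subset V(\rho)$ and of displacement at most $D$, where $h\le D\le\lambda$. Then $\Theta$ agrees on $V(2\rho)$ with a $\lambda'$-regular ambient isotopy of displacement at most $9nD$, supported in $\tr_\Theta(V(\rho)\cap N_{9nh}(S))$.
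\end{proposition}

\begin{proof}
Suppose that the data $V^j,\rho_j,h_j,D_j,S_j,\Theta^j$ admit no solution with $\lambda'=j$. Translate the $V^j$ into a fixed ball. They have boundedly many pieces, each homothetic to one of finitely many domains. After passing to a subsequence, their depth functions converge uniformly to that of a thin set $V$, the numbers $\rho_j,h_j,D_j$ converge to $\rho,h,D$, and the nonempty sets $\overline{S_j}$ converge to a compact set $S$.

By (R2), we can reparametrize each $\Theta^j$ to be Lipschitz in $s$ for the $C^1$ norm, with a constant independent of $j$. By (R1) and the Arzel\`a--Ascoli theorem, we may assume that $\Theta^j_s\to\Theta_s$ in $C^1$ on $V(1.1\rho)$, uniformly in $s$. The limit consists of $\lambda$-bi-Lipschitz maps and is supported in $S$.

Delay $\Theta$ slightly in time and mollify $\Theta-\id$ in $(y,s)$. This gives a $C^\infty$ isotopy $\Theta^\sharp$ of a neighborhood of the closure of $O=V(1.2\rho)$, supported in $N_h(S)$, of displacement at most $D$, and as $C^1$-close to $\Theta$ as we wish. Proposition \ref{prop:smoothcover} gives an ambient isotopy $G^\sharp$, equal to $\Theta^\sharp$ on $V(1.8\rho)$, of displacement at most $8nD$, and supported in $\tr_{\Theta^\sharp}(A)$, where $A=O\cap N_{(8n+1)h}(S)$.

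Let $\psi$ be a cut-off function with compact support in $O$ and equal to $1$ on $V(1.8\rho)$, chosen before $\Theta^\sharp$. Define $E^j_s$ by
$$E^j_s(\Theta^\sharp_s(y))=\Theta_s^\sharp(y)+\psi(y)\big(\Theta^j_s(y)-\Theta^\sharp_s(y)\big),\qquad y\in O,$$
and as the identity elsewhere. If $\Theta^\sharp$ is close enough to $\Theta$ and $j$ is large, then $E^j_s$ is $C^1$-close to the identity, and so is a diffeomorphism. The isotopy $E^jG^\sharp$ is regular with a constant independent of $j$. It has displacement at most $9nD_j$, equals $\Theta^j$ on $V(1.8\rho)\supset V^j(2\rho_j)$, and is supported in $\tr_{\Theta^\sharp}(A)$.

Finally, there is $c>0$, independent of $\Theta^\sharp$, such that $N_c(A)\subset V^j(\rho_j)\cap N_{9nh_j}(S_j)$ for large $j$. For $y\in A$, the set $\Theta^j_s(B(y,c))$ contains $B(\Theta^j_s(y),c/\lambda)$, and hence contains $\Theta_s^\sharp(y)$. So $E^jG^\sharp$ also has the required support, which is a contradiction for large $j$.
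\end{proof}

\begin{proposition}\label{prop:globalcover}
For every $\lambda$ there is $\lambda'$ with the following property. Let $V$ be a thin set whose pieces have diameter at most $\lambda$ and meshes in $[1/\lambda,h]$, where $h\le\lambda$, and let $\rho\in[1/\lambda,1/8]$. Let $W$ be open, and let $\Theta$ be a $\lambda$-regular isotopy of $W\cup V(\rho)$, supported in a set $S\subset V(\rho)$ with $W\cap N_{9nh}(S)=\emptyset$. Then $\Theta$ agrees on $W\cup V(2\rho)$ with a $\lambda'$-regular ambient isotopy supported in $\tr_\Theta(V(\rho))$.
\end{proposition}

\begin{proof}
Put $D_i=(9n+1)^i\lambda$ and $R=2\lambda+2D_{2^n}+1$. Tile $\R^n$ by cubes of side $R$, and give them $2^n$ colors so that cubes of the same color are at distance at least $R$. Assign each piece of $V$ to a cube that it meets. The pieces assigned to one cube form a \emph{cluster}, which is a thin set of bounded diameter.

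We treat the colors in turn. Before the $i$-th step we have a regular isotopy $\Theta'$ of displacement at most $D_{i-1}$, defined on $W$, on the treated pieces of $V(2\rho)$, and on the untreated pieces of $V(\rho)$. It is supported in the part of $S$ lying in untreated pieces. Initially $\Theta'=\Theta$.

Apply Proposition \ref{prop:cover} to $\Theta'$ on each cluster of color $i$. By the choice of $R$, the resulting supports are at mutual distance at least $1$. So the isotopies combine into one regular ambient isotopy $G^i$ of displacement at most $9nD_{i-1}$. By Remark \ref{rem:trace}, $G^i$ fixes $W$ and all stationary points of $\Theta'$ in clusters of other colors. Hence $(G^i)^{-1}\Theta'$ has the properties required before the next step.

By induction, each $G^i$ is supported in $\tr_\Theta(V(\rho))$, so it preserves this set, and the traces of the untreated pieces remain in it. The product $G^1\cdots G^{2^n}$ is the required isotopy.
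\end{proof}

For the rest of this section, fix $L$ and a definable family $\mathcal X$ of compact subsets of $\R^n$ of dimension at most $n-3$, closed under translations and dilations. We always take $X\in\mathcal X$, and $f$ is an $L$-Lipschitz isotopy of $X$. A constant is \emph{uniform} if it depends only on $L$, $\mathcal X$ and the constants in the hypotheses at hand.

\begin{definition}\label{def:carrier}
Let $\Psi$ be an isotopy of an open set $U$ by $C^\infty$ maps.
\begin{itemize}
\item $\Psi$ is \emph{$\lambda$-regular along $f$} if it satisfies (R1) and, for every unit ball $B$ meeting $U$, there is $a\in X$ with $\dist(a,B)\le\lambda$ such that $s\mapsto(\Psi_s-f_s(a))|_{U\cap B}$ is continuous and has length at most $\lambda$ in the $C^1$ norm.
\item $\Psi$ is \emph{$\eps$-shadowed} if for every $y\in U$ there is $x\in X$ such that $|\Psi_s(y)-f_s(x)|\le\eps$ for all $s$. In particular, $|y-x|\le\eps$.
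\item $\Psi$ is an \emph{$(\eps,\lambda)$-carrier} of $A\subset X$ if it has both properties and $\Psi_s(U)\supset N_{1/\lambda}(f_s(A))$ for all $s$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:calculus}
If $\Psi$ and $\Psi'$ are $\eps$-shadowed, the triangle inequality gives
\begin{equation}\label{eq:shadow}
\begin{aligned}
|y-y'|&\le L|\Psi_s(y)-\Psi'_s(y')|+4L\eps,\\
|\Psi_s(y)-\Psi'_s(y')|&\le L|y-y'|+4L\eps .
\end{aligned}
\end{equation}
This also holds with $f$ in place of $\Psi'$. Suppose in addition that $\Psi$ and $\Psi'$, defined on $U$ and $U'$, are $\lambda$-regular along $f$. We will use two operations.
\begin{enumerate}[label=(\alph*)]
\item Let $G$ be a regular ambient isotopy supported in $U$, of displacement at most $D$. Then $\Psi G$ has the same images as $\Psi$, is $L(D+3\eps)$-shadowed, and is regular along $f$ with a uniform constant.
\item If $\Psi'_s(U')\subset\Psi_s(U)$ for all $s$, then $\Theta=\Psi^{-1}\Psi'$ has displacement at most $4L\eps$ and is regular with a uniform constant.
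\end{enumerate}
In both cases the trace of a unit ball meets boundedly many unit balls. By Definition \ref{def:lip}, a single point $a$ serves for all of them, at the cost of a uniform constant. Now (a) follows from the chain rule. For (b), put $u=\Theta_s(y)$. Then
$$|\Theta_t(y)-\Theta_s(y)|\le\lambda\,\big|(\Psi'_t(y)-\Psi'_s(y))-(\Psi_t(u)-\Psi_s(u))\big|,$$
and the term $f_t(a)-f_s(a)$ cancels on the right. The bounds on derivatives follow from $D\Theta_s=(D\Psi_s\circ\Theta_s)^{-1}D\Psi'_s$.
\end{remark}

\begin{proposition}\label{prop:local}
For every $\eps>0$ there is a uniform $\lambda\ge16$ with the following property. For each $a\in X$ there are a thin domain $V\subset B(a,3)$, with mesh in $[1/\lambda,\eps]$, and an isotopy $H$ of $V$ which is $\eps$-shadowed, is $\lambda$-regular along $f$, and satisfies
$$H_s(V(4/\lambda))\supset N_{1/\lambda}\big(f_s(X\cap B(a,2))\big)\quad\text{for all }s.$$
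\end{proposition}

\begin{proof}
The conclusion becomes weaker as $\lambda$ grows. Suppose that it fails for $(X_j,f^j,a_j)$ with $\lambda=j$. We may assume that $a_j=0$. Put $T_j=X_j\cap\overline B(0,2)$ and $g^j_s=f^j_s-f^j_s(0)$.

For each $l\ge1$, choose a $1/l$-dense subset $E_{j,l}\subset T_j$ with at most $m_l$ points, where $m_l$ is independent of $j$. The function
$$\tau_j(s)=s+\sum_{l\ge1}\frac{1}{2^lm_l}\sum_{x\in E_{j,l}}\operatorname{length}\big(t\mapsto g^j_t(x),\ 0\le t\le s\big)$$
is continuous, strictly increasing and at most $1+2L$. Reparametrize $f^j$ by $\tau_j/\tau_j(1)$. The maps $g^j$ then have a common modulus of continuity on $T_j\times I$. After passing to a subsequence, their graphs converge to the graph of an isotopy $g$ of a compact set $T$ by $L$-bi-Lipschitz embeddings. By Theorem \ref{thm:limits}, $T$ is definable and $\dim T\le n-3$.

By Remark \ref{rem:LCC} and Proposition \ref{prop:top}, there is an ambient isotopy $H^0$ of $\Sp^n=\R^n\cup\{\infty\}$ with $H^0_s(T)=g_s(T)$ and $|H^0_s-g_s|<\eps/4$ on $T$. Choose $h<\min\{\eps,1/\sqrt n\}$ so small that
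\begin{equation}\label{eq:close}
|H^0_s(y)-g_s(x)|<\eps/2\quad\text{whenever }x\in T,\ |y-x|\le\sqrt n\,h,\ s\in I.
\end{equation}
The $2$-skeleton of a generic grid of mesh $h$ misses $T$. Let $V$ be the union of the open stars of the open cells of this grid that meet $T$. Then $V$ is a thin domain, each of its points is within $\sqrt n\,h$ of $T$, and $T\subset V(\rho)$ for some $\rho>0$.

By Proposition \ref{prop:smoothing}, there is a $C^\infty$ ambient isotopy $H^1$ which still satisfies \eqref{eq:close} and $g_s(T)\subset H^1_s(V(\rho))$. By compactness, $H^1_s(V(\rho))\supset N_{\delta}(g_s(T))$ for some $\delta>0$ and all $s$. For large $j$, the isotopy $H^1_s|_V+f^j_s(0)$ has all the required properties, with a constant independent of $j$. This is a contradiction.
\end{proof}

The essential point of the next statement is that $\Psi$ and $\lambda$ do not depend on $\Xi$.

\begin{proposition}\label{prop:carrier}
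There is a uniform $\lambda\ge2$ such that $X$ has a $(1/2,\lambda)$-carrier $\Psi$, defined on a set $U$, with the following property.
\begin{itemize}
\item[$(*)$] Let $\Xi$ be an isotopy of an open set $\Omega$ which is $\mu$-shadowed and $\mu$-regular along $f$, with $\Xi_s(\Omega)\supset N_1(f_s(X))$ for all $s$. Then $\Xi G=\Psi$ on $U$ for some $\mu'$-regular ambient isotopy $G$ supported in $\Omega$, where $\mu'$ depends only on $\mu$, $L$ and $\mathcal X$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a maximal $1$-separated subset of $X$. Give its points $m=m(n)$ colors, so that points of the same color are at distance at least $10$. Let $Z_j$ be the set of points of the first $j$ colors, and put $A_j=X\cap N_{2-j/m}(Z_j)$. Thus $A_0=\emptyset$ and $A_m=X$. Set
$$b=\frac1{5m},\qquad M=L(36nL+3),\qquad \eps_j=\frac{b}{8L}\,M^{j-m}.$$
We construct by induction an $(\eps_j,\lambda_j)$-carrier of $A_j$ satisfying $(*)$, with $\lambda_j$ uniform. For $j=0$ take $U=\emptyset$.

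Let $\Psi$, defined on $U$, be such a carrier for some $j<m$. Put $A=X\cap N_{2-(j+1)/m}(Z_j)$, so that $X\cap N_{5b}(A)\subset A_j$. Apply Proposition \ref{prop:local} with
$$\eps'=\min\{\eps_j,\ 1/(2\lambda_j),\ b/(9n)\}$$
at each point $a$ of color $j+1$. This gives a uniform constant, which we write as $1/\rho$, and thin domains $V_a\subset B(a,3)$ with their isotopies. Let $V=\bigcup_aV_a$, and denote all these isotopies by $H$.

\smallskip
\emph{Matching.} Let $V'_a\subset V_a$ be the union of the open stars of the open cells of $V_a$ that meet $N_{3b}(A)$. It is a thin domain contained in $N_{4b}(A)$, and its depth function agrees with that of $V_a$ on $N_{2b}(A)$. Its points are shadowed, for $H$, by points of $A_j$. Since $\eps'<1/\lambda_j$, it follows that $H_s(V'_a)\subset\Psi_s(U)$.

By Remark \ref{rem:calculus}(b), $\Psi^{-1}H$ is a regular isotopy of $V_a'$ of displacement at most $4L\eps_j$. By Proposition \ref{prop:cover}, it agrees on $V'_a(2\rho)$ with a regular ambient isotopy of displacement at most $36nL\eps_j$, supported in $U\cap B(a,4)$. Let $G'$ be the union of these ambient isotopies, and put $\hat\Psi=\Psi G'$. By Remark \ref{rem:calculus}(a), $\hat\Psi$ is $\eps_{j+1}$-shadowed and uniformly regular along $f$. Moreover,
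\begin{equation}\label{eq:match}
\hat\Psi=H\quad\text{on }V(2\rho)\cap N_{2b}(A)\subset U .
\end{equation}

\smallskip
\emph{Gluing.} Put $W=U\cap N_b(A)$. By \eqref{eq:match}, we can define $\Psi'$ on $W\cup V(2\rho)$ to be $\hat\Psi$ on $W$ and $H$ on $V(2\rho)$. It is $\eps_{j+1}$-shadowed and satisfies the length condition of Definition \ref{def:carrier} with a uniform constant.

To check (R1), take two points $y,y'$ of the domain. If $|y-y'|<b$, then either both lie in one $V_a(2\rho)$, or $\Psi'=\hat\Psi$ at both. In these cases the estimates are known. If $|y-y'|\ge b\ge8L\eps_{j+1}$, the bi-Lipschitz estimates follow from \eqref{eq:shadow}, and the estimate for the derivative follows from its boundedness. In particular, $\Psi'$ is an isotopy.

Let $x\in A$. A point at distance less than $\min\{1/\lambda_j,\eps_{j+1}\}$ from $f_s(x)$ equals $\hat\Psi_s(y)$ for some $y\in U$. By \eqref{eq:shadow}, $|y-x|\le5L\eps_{j+1}<b$, so $y\in W$. The remaining points of $A_{j+1}$ lie in the balls $B(a,2)$, where Proposition \ref{prop:local} applies. Hence the restriction of $\Psi'$ to $U'=W\cup V(4\rho)$ is an $(\eps_{j+1},\lambda_{j+1})$-carrier of $A_{j+1}$, with $\lambda_{j+1}$ uniform.

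\smallskip
\emph{Property $(*)$.} Let $\Xi$ be given, and let $G$ be provided by $(*)$ for $\Psi$. Since $U\subset N_1(X)\subset\Omega$, the isotopy $\hat\Xi=\Xi GG'$ has the same images as $\Xi$ and equals $\hat\Psi$ on $U$. The images of $\Psi'$ lie in $N_1(f_s(X))$. By Remark \ref{rem:calculus}, $\Theta=\hat\Xi^{-1}\Psi'$ is therefore a regular isotopy of $W\cup V(2\rho)$, with values in $\Omega$ and with a constant depending only on $\mu,L,\mathcal X$.

By \eqref{eq:match}, $\Theta$ is supported in $S=V(2\rho)\setminus N_{2b}(A)$, and $\dist(S,W)\ge b\ge9n\eps'$. Proposition \ref{prop:globalcover} gives a regular ambient isotopy $G''$, supported in $\Omega$ and equal to $\Theta$ on $U'$. Then $\Xi GG'G''=\Psi'$ on $U'$. This completes the induction.
\end{proof}

\section{Extension Theorem for Lipschitz isotopies}

\begin{theorem}\label{main}
Let $n\ge5$ and let $X\subset\R^n$ be a compact definable set with $\dim X\le n-3$. Every $L$-Lipschitz isotopy of $X$ extends to an $L'$-Lipschitz isotopy of $\R^n$, where $L'$ depends only on $X$ and $L$.
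\end{theorem}

\begin{proof}
Let $f$ be the isotopy and fix $x_0\in X$. Composing with translations, we may assume that $x_0$ is stationary. We may also assume that $X\ne\{x_0\}$. Let $\mathcal X$ be the family of images of $X$ under translations and dilations, and let $\lambda$ be given by Proposition \ref{prop:carrier}. Put $r_k=\lambda^{1-k}\diam X$ for $k\ge1$.

Apply Proposition \ref{prop:carrier} to the set $X/r_k$ and the isotopy $f_s(r_kx)/r_k$, and scale back. We obtain isotopies $\Psi^k$ of open sets $U^k$ such that
$$X\subset U^k\subset N_{r_k}(X),\qquad \Psi^k_s(U^k)\supset N_{r_{k+1}}(f_s(X)).$$
Let $\Psi^0$ be the constant isotopy of $U^0=B(x_0,(L+1)r_1)$. Its image contains $N_{r_1}(f_s(X))$.

After rescaling by $1/r_{k+1}$, each $\Psi^k$, $k\ge0$, satisfies the hypotheses on $\Xi$ in $(*)$, with a uniform $\mu$ independent of $k$. So there are ambient isotopies $G^k$, supported in $U^k$, with
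$$\Psi^kG^k=\Psi^{k+1}\quad\text{on }U^{k+1}.$$
By Remark \ref{rem:calculus}(a), the rescaled $\Psi^kG^k$ is regular along the rescaled $f$, with a constant $L'$ independent of $k$. Rescaling does not change first derivatives. Hence $F=\Psi^kG^k$ satisfies, at every $y\in U^k$,
\begin{equation}\label{eq:final}
\|DF_s(y)^{\pm1}\|\le L',\qquad \operatorname{length}\big(s\mapsto DF_s(y)\big)\le L'.
\end{equation}

Put $\Phi^k=G^0G^1\cdots G^k$ and $\Phi^{-1}=\id$. Since $G^k$ preserves $U^k$ and fixes its complement, induction gives
$$\Phi^k=\Psi^kG^k\ \text{ on }U^k,\qquad \Phi^k=\Phi^{k-1}\ \text{ on }\R^n\setminus U^k .$$
So $\Phi^k$ satisfies \eqref{eq:final} on $U^k$, on its closure by continuity, and elsewhere by induction. Integrating along segments, for $\Phi^k_s$ and for its inverse, we see that every $\Phi^k$ is an $L'$-Lipschitz isotopy of $\R^n$.

Near a point outside $X$, the sequence $\Phi^k$ is eventually constant. For $x\in X$ we have $\Phi^k_s(x)=\Psi^{k+1}_s(x)$, and this tends to $f_s(x)$ by \eqref{eq:shadow}. Thus $\Phi^k$ converges to a family $\Phi$ that extends $f$ and is continuous in $s$ at every point. The inequalities of Definition \ref{def:lip} pass to the limit. Each $\Phi_s$ is onto, because its image is open and closed.
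\end{proof}

A family of closed germs $(X_s,0)\subset\R^n$, $s\in I$, is \emph{definably outer Lipschitz trivial} if a compact representative of $X_0$ has a definable isotopy by uniformly bi-Lipschitz embeddings that fix $0$ and map $(X_0,0)$ onto $(X_s,0)$. Remark \ref{rem:definable} and Theorem \ref{main} give the following.

\begin{corollary}\label{cor:families}
Let $(X_s,0)\subset\R^n$, $n\ge5$, be a definably outer Lipschitz trivial family of codimension at least three. Then the trivialization extends to an isotopy of $\R^n$ by uniformly bi-Lipschitz homeomorphisms. In particular, all the germs $X_s$ are ambient bi-Lipschitz equivalent.
\end{corollary}

The next special case is needed in Section \ref{sec:BG}.

\begin{corollary}\label{cor:ball}
Let $B\subset\R^k\subset\R^n$ be a closed ball, with $k\le n-3$ and $n\ge5$. Every definable bi-Lipschitz embedding $\phi:B\to\R^n$ extends to a bi-Lipschitz homeomorphism of $\R^n$.
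\end{corollary}

\begin{proof}
Let $p$ be an interior point at which $\phi$ is differentiable. The maps
\begin{equation}\label{eq:zoom}
\phi_s(x)=\phi(p)+s^{-1}\big(\phi(p+s(x-p))-\phi(p)\big),\qquad 0<s\le1,
\end{equation}
are uniformly bi-Lipschitz and converge, as $s\to0$, to an affine embedding $\phi_0$. Apply Theorem \ref{main} to the definable isotopy $\phi_{1-s}\phi^{-1}$ of $\phi(B)$. We get a bi-Lipschitz homeomorphism $\Phi_1$ with $\Phi_1\phi=\phi_0$, and $\phi_0$ extends to an affine automorphism.
\end{proof}

\begin{remark}\label{rem:sharp}
The deformation \eqref{eq:zoom} exists in every codimension, which has two consequences.

First, the bound on the codimension is sharp. For $n\ge4$, take the product of a cube of dimension $n-4$ with the cone in $\R^4$ over a polygonal trefoil. This is a definable bi-Lipschitz ball of codimension two, and \eqref{eq:zoom} deforms it to a flat ball. The ball is not locally flat at the interior points of its axis, so the deformation does not extend even topologically.

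Second, taking $k=n$ shows that every definable ambient bi-Lipschitz map is joined, on a ball, to an affine map. So the existence of the isotopy in Theorem \ref{main} is, up to a reflection, a necessary condition for an outer equivalence to have a definable ambient extension.
\end{remark}

\section{The conjecture of Birbrair and Gabrielov for conical germs}\label{sec:BG}

\begin{definition}
For a compact definable subset $N$ of a unit sphere, let $CN=\{rx: x\in N,\ 0\le r\le1\}$. A closed definable germ $(X,0)\subset\R^n$ is \emph{conical} if, for some $N$, there is a definable outer bi-Lipschitz map $\phi$ from $CN$ onto a neighborhood of $0$ in $X$, with $\phi(0)=0$. It is \emph{smoothly conical} if $N$ can be taken to be a $C^1$ manifold without boundary.

The \emph{tangent cone} $C_0X$ is the set of limits of sequences $x_j/r_j$, with $x_j\in X$ and $r_j\to0^+$. The \emph{embedded link} of $X$ is the pair $(\Sp^{n-1}_t,X\cap\Sp^{n-1}_t)$ for small $t>0$.
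\end{definition}

The rescaling in the next proof is the one used by Sampaio \cite{Sam} to compare tangent cones.

\begin{theorem}\label{thm:cone}
For $n\ge5$, every conical germ of codimension at least three in $\R^n$ is ambient bi-Lipschitz equivalent to its tangent cone.
\end{theorem}

\begin{proof}
Let $\phi:CN\to X$ be $L$-bi-Lipschitz. The maps $\phi_r(z)=\phi(rz)/r$, $0<r\le1$, are $L$-bi-Lipschitz. By the monotonicity theorem they converge pointwise as $r\to0$, and hence uniformly. The limit $\phi_0$ is definable, $L$-bi-Lipschitz and positively homogeneous. Its image lies in $C_0X$ and contains $C_0X\cap B(0,1/L)$. Apply Theorem \ref{main} to the definable isotopy $\phi_{1-s}\phi^{-1}$ of $\phi(CN)$.
\end{proof}

A submanifold is \emph{locally Lipschitz flat} if near each of its points some bi-Lipschitz chart of the ambient manifold maps it to a linear subspace. We use the following case of a theorem of Luukkainen, which extends Sullivan's Lipschitz Hauptvermutung to pairs.

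\begin{theorem}[\cite{Luu01}]\label{thm:pairs}
Let $A,B\subset\Sp^m$ be closed, locally Lipschitz flat submanifolds of dimension $q$, with $m\ne4$ and $q\ne4$. If the pairs $(\Sp^m,A)$ and $(\Sp^m,B)$ are homeomorphic, then they are bi-Lipschitz homeomorphic.
\end{theorem}

\begin{theorem}\label{thm:BG}
Let $X,Y\subset\R^n$ be smoothly conical germs of dimension $k\le n-3$, where $n\ge6$ and $k\ne5$. If their embedded links are homeomorphic, then $X$ and $Y$ are ambient bi-Lipschitz equivalent.
\end{theorem}

\begin{proof}
Keep the notation of the preceding proof. Since $\phi_0$ is homogeneous and bi-Lipschitz, $e_0=\phi_0/|\phi_0|$ is a definable bi-Lipschitz embedding of $N$ with image $C_0X\cap\Sp^{n-1}$. This image is locally Lipschitz flat: use stereographic projection and apply Corollary \ref{cor:ball} in $\R^{n-1}$ to small coordinate balls of $N$.

\begin{afirm}
The embedded link of $X$ is homeomorphic to $(\Sp^{n-1},e_0(N))$.
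\end{afirm}

\begin{proof}
The map $u(r,x)=\phi(rx)$ is $C^1$ on a dense open definable subset $\Delta$ of $(0,1)\times N$, and $\|D_xu\|\le Lr$ there. A bounded definable function $v$ satisfies $rv'(r)\to0$ as $r\to0$. Let $(r,x(r))$ be a definable arc in $\Delta$. Applying this fact to $x(r)$ and to $u(r,x(r))/r$, we find that $\partial_ru(r,x(r))\to\phi_0(x(0))$.

By curve selection, $\partial_ru(r,x)-\phi_0(x)\to0$ uniformly on $\Delta$ as $r\to0$. So there is $r_0$ such that $\partial_r|u|\ge1/(2L)$ at the points of $\Delta$ with $r\le r_0$. For $x$ in a dense subset of $N$, we have $(r,x)\in\Delta$ for all but finitely many $r$. By continuity, $r\mapsto|u(r,x)|$ therefore increases on $[0,r_0]$ at rate at least $1/(2L)$ for every $x\in N$.

For small $t>0$ there is thus a unique $r=r(t,x)\le Lt$ with $|u(r,x)|=t$, and it depends continuously on $(t,x)$. The maps
$$e_t(x)=u(r,x)/t=\phi_r(x)/|\phi_r(x)|$$
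are embeddings of $N$ with images $t^{-1}(X\cap\Sp^{n-1}_t)$, and they converge uniformly to $e_0$. They are $1$-LCC by Remark \ref{rem:LCC}. The affirmation follows from Proposition \ref{prop:top}, applied in $\Sp^{n-1}$.
\end{proof}

The same holds for $Y$. By Theorem \ref{thm:pairs}, some bi-Lipschitz homeomorphism of $\Sp^{n-1}$ maps $C_0X\cap\Sp^{n-1}$ onto $C_0Y\cap\Sp^{n-1}$. Its radial extension is an ambient bi-Lipschitz equivalence between $C_0X$ and $C_0Y$. By Theorem \ref{thm:cone}, $X$ and $Y$ are ambient bi-Lipschitz equivalent.
\end{proof}

\end{document}
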